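\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\QPois}{\mathrm{QPois}}
\newcommand{\Quad}{\mathrm{Quad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\X}{\mathfrak X}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title{Murphy's law for Poisson structures on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Poisson structures on $\PP^n$ form a scheme cut out by quadrics. We show that, given any affine scheme $Y$ of finite type over $\Q$, for all large $n$ some open part of this scheme maps smoothly onto $Y$ with irreducible fibres.

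It follows that every singularity defined over $\Q$ occurs, and that the irreducible components need not be generically reduced or unirational. We deduce that the same singularities occur in the moduli of quantum polynomial rings.
\end{abstract}

A Poisson structure on a projective space is a bivector field $\pi$ whose Schouten bracket $[\pi,\pi]$ vanishes. These equations define a closed subscheme $\Pois(\PP^n)$ of the vector space of bivector fields. Bondal \cite{Bondal} began its study as a first approximation to the moduli of noncommutative projective spaces, and describing its irreducible components has since been a basic problem of projective Poisson geometry; see \cite{Polishchuk} and the survey \cite{PymSurvey}.

The answer is known for $n\leq 3$. For $n=3$ there are six components, by work of Cerveau and Lins Neto \cite{CLN} and of Loray, Pereira and Touzet \cite{LPT}, and Pym \cite{PymP3} found their quantizations. In higher dimension only particular components are understood. Lima and Pereira \cite{LP} showed that in even dimension the diagonal structures give one. Matviichuk, Pym and Schedler \cite{MPS} obtained a local model of the moduli space near log symplectic structures with normal crossings, which led them to forty components for $\PP^4$. They later constructed components on the noncommutative side as well \cite{MPS2}.

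In this local model the moduli space can be singular, but its branches are governed by linear equations. One would like to know how much of this good behaviour is general. Is there any restriction on the singularities of $\Pois(\PP^n)$? Are its components generically reduced, or unirational? The worst possible answer to the first question is what Vakil \cite{Vakil} calls \emph{Murphy's law}: every singularity occurs, up to a smooth factor. To our knowledge these questions were open. Our main result answers all of them in characteristic zero.\\

\textbf{Theorem \ref{thm:main}} Let $Y$ be an affine scheme of finite type over $\Q$. For every sufficiently large $n$ there are an open subscheme $U\subset \Pois(\PP^n)$ and a smooth surjective morphism $U\to Y$ whose geometric fibres are irreducible and unirational.\\

The proof has two steps. We first write down a torus $T$ such that an open set of $T$-invariant Poisson structures encodes a configuration of points and lines in the plane. Such configurations are the usual source of universality theorems \cite{Mnev,Vakil,LV}. We then remove the invariance condition. Adding a generic element of $\Lambda^2\mathfrak t$ to an invariant Poisson structure does not affect its invariant deformations, but it makes the rest of the deformation complex exact in the relevant degrees.

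Torus actions were used for results of this kind by Payne \cite{Payne} and Jelisiejew \cite{Jel}. Adding an element of $\Lambda^2\mathfrak t$ is the semiclassical form of the twists of \cite{AST,Zhang}, and computing the cohomology of a diagonal Poisson structure one weight at a time is a known technique \cite{Monnier,MPS}.

Kontsevich's formality theorem carries the local part of the statement over to noncommutative algebra.\\

\textbf{Theorem \ref{thm:quantum}} Up to a smooth factor, every singularity defined over $\Q$ is the base of a versal graded deformation of a Koszul, Artin--Schelter regular algebra with the Hilbert series of a polynomial ring.\\

\noindent\textbf{Notation and conventions}
Schemes are of finite type over $\Q$, except in Section \ref{sec:quantum} and the Appendix, where they are over $\C$. We write $V$ for the span of the coordinates $x_1,\dots,x_N$ on $\mathbb A^N$. We put $\partial_x=\partial/\partial x$ and $E_x=x\partial_x$, and $E=\sum_s E_{x_s}$ is the Euler vector field. The Lie algebra of $\GL(V)$ is identified with the linear vector fields.

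Signs are chosen so that, for vector fields $X,X'$ and a polyvector field $\gamma$,
\begin{equation}\label{eq:leibniz}
[X\wedge X',\gamma]=X\wedge[X',\gamma]-X'\wedge[X,\gamma].
\end{equation}
The \emph{inputs} of a monomial $xx'\partial_y\wedge\partial_{y'}$ are $y,y'$, and its \emph{outputs} are $x,x'$.

\section{Quadratic Poisson structures, twists and configurations}

This section collects the three elementary constructions on which the proof rests.\\

\noindent\textbf{Quadratic Poisson structures}

Let $\X^k$ be the space of $k$-vector fields on $\mathbb A^N$ whose coefficients are homogeneous of degree $k$. These are the polynomial polyvector fields that commute with $E$.

\begin{Definition}
The scheme of quadratic Poisson structures is the closed subscheme $\QPois_N\subset\X^2$ defined by $[\pi,\pi]=0$.
\end{Definition}

Regard polyvector fields as functions of the $x_s$ and of odd variables $\theta_s=\partial_{x_s}$, and let $\dv=\sum_s\frac{\partial}{\partial x_s}\frac{\partial}{\partial\theta_s}$. This operator squares to zero, is $\GL(V)$-equivariant, and is a derivation of the Schouten bracket. We need the following correspondence at the level of schemes.

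\begin{Proposition}[\cite{Bondal,Polishchuk}]\label{prop:cone}
For $N\geq 4$, the scheme $\Pois(\PP^{N-1})$ is isomorphic to the closed subscheme of $\QPois_N$ defined by $\dv\pi=0$.
\end{Proposition}

\begin{proof}
The Euler sequence identifies $H^0(\PP^{N-1},\Lambda^kT_{\PP^{N-1}})$ with $\X^k/E\wedge\X^{k-1}$ for $k<N$, compatibly with brackets. For $\gamma\in\X^k$ we have $\dv(E\wedge\gamma)+E\wedge\dv\gamma=N\gamma$. Hence $\ker\dv$ is a complement of $E\wedge\X^{k-1}$. It is closed under the bracket, so the equations of the two schemes correspond.
\end{proof}

\noindent\textbf{Twisting by a torus}

Let $T\subset\GL(V)$ be a torus of diagonal matrices containing the scalars. Let $\mathfrak t$ be its Lie algebra and $\mathfrak t_0$ the traceless part, so that $\mathfrak t=\mathfrak t_0\oplus\Q E$. A polyvector field $\gamma$ has weight $\mu\in\mathfrak t^*$ if $[X,\gamma]=\mu(X)\gamma$ for all $X\in\mathfrak t$. We write $\X^k_{\neq}$ for the sum of the weight spaces of $\X^k$ of nonzero weight.

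We view $\Lambda^2\mathfrak t$ as a subspace of $\X^2$. For $R\in\Lambda^2\mathfrak t$ define $R(\mu)\in\mathfrak t$ by the rule $(X\wedge X')(\mu)=\mu(X')X-\mu(X)X'$. By \eqref{eq:leibniz},
\begin{equation}\label{eq:twist}
[R,\gamma]=R(\mu)\wedge\gamma\qquad\text{if $\gamma$ has weight $\mu$.}
\end{equation}
In particular, if $\pi$ is a $T$-invariant Poisson structure, so is $\pi+R$. Up to sign $\dv R=R(\mathrm{tr})$, so $\dv R=0$ exactly when $R\in\Lambda^2\mathfrak t_0$.

\begin{Definition}
A $T$-invariant geometric point $\pi$ of $\QPois_N$ is \emph{nonresonant} if the following complex is exact:
\begin{equation}\label{eq:complex}
0\longrightarrow\X^1_{\neq}\xrightarrow{[\pi,-]}\X^2_{\neq}\xrightarrow{[\pi,-]}\X^3_{\neq}.
\end{equation}
\end{Definition}

By semicontinuity of ranks, this is an open condition on invariant Poisson structures.

\begin{Proposition}\label{prop:twist}
Suppose that $\dim\mathfrak t_0\geq4$. For every $T$-invariant geometric point $\pi$ of $\QPois_N$ there is an $R\in\Lambda^2\mathfrak t_0$ such that $\pi+R$ is nonresonant.
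\end{Proposition}

\begin{proof}
Let $\chi_s$ be the weight of $x_s$. Choose four of these weights with linearly independent restrictions to $\mathfrak t_0$. A nonzero weight $\mu$ of $\X^\bullet$ vanishes on $E$, so it is nonzero on $\mathfrak t_0$. At least three of the four chosen weights are therefore not proportional to $\mu$ on $\mathfrak t_0$. For each of these, $R\mapsto\chi_s(R(\mu))$ is a nonzero linear form on $\Lambda^2\mathfrak t_0$. There are finitely many $\mu$, so we can fix $R$ such that each vector field
$$R(\mu)=\sum_s\chi_s(R(\mu))\,x_s\partial_{x_s}$$
has at least three nonzero coefficients.

The polynomial polyvector fields with differential $R(\mu)\wedge-$ form the Koszul cochain complex of these coefficients. They generate an ideal of depth at least three, so the complex has no cohomology in degrees $\leq2$. By \eqref{eq:twist}, its part of weight $\mu$ is the part of weight $\mu$ of $(\X^\bullet,[R,-])$. Hence $R$ is nonresonant.

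By openness, $R+\varepsilon\pi$ is nonresonant for all but finitely many $\varepsilon\in\Q$. For such an $\varepsilon\neq0$, so is $\pi+\varepsilon^{-1}R$.
\end{proof}

\noindent\textbf{Configurations of points and lines}

Let $W=\Q^3$. Nonzero vectors $p\in W$ and $l\in W^*$ represent points and lines of a projective plane. A \emph{frame} is a set of four points, no three of them collinear. The next statement is von Staudt's construction. It is easier than Mn\"ev's theorem \cite{Mnev,LV}, because we do not need to exclude accidental incidences.

\begin{Proposition}\label{prop:staudt}
Let $Y$ be an affine scheme. There are finite sets $I,J$, a subset $\mathcal I\subset I\times J$, and an open subscheme $\mathcal C$ of
$$\{(p,l)\in(W\setminus0)^I\times(W^*\setminus0)^J\ :\ l_j(p_i)=0\text{ for }(i,j)\in\mathcal I\}$$
with the following properties.
\begin{enumerate}
\item $\mathcal C$ is stable under $K=(\GL(W)\times\Gm^I\times\Gm^J)/\Gm$, and $\mathcal C\cong K\times Y$ equivariantly.
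\item $I$ contains two disjoint quadruples, each of which labels a frame at every point of $\mathcal C$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write each equation of $Y$ as an equality of two polynomials with nonnegative integer coefficients, and introduce a variable for each step in their evaluation. This presents $Y$ in variables $y_2,\dots,y_d$ by equations of the forms $y_s+y_t=y_r$ and $y_sy_t=y_r$, where $0\leq s,t,r\leq d$, $y_0=0$ and $y_1=1$.

Start with four points $q_0,q_1,q_h,q_v$, required to form a frame. A unique projective transformation takes them to the affine points $(0,0)$ and $(1,1)$ and to the horizontal and vertical points at infinity. Below, each join $\vee$ or meet $\cap$ introduces a new label together with its two incidences.

Introduce the lines $\Delta=q_0\vee q_1$ and $\ell_\infty=q_h\vee q_v$, and the point $q_\infty=\Delta\cap\ell_\infty$. For $2\leq s\leq d$ introduce a point $q_s$ incident to $\Delta$, with the open condition that it is not on $\ell_\infty$. Thus $q_s=(y_s,y_s)$ with $y_s$ a free parameter. For $0\leq s,t\leq d$ put
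$$h_s=q_s\vee q_h,\qquad v_s=q_s\vee q_v,\qquad q_{st}=v_s\cap h_t=(y_s,y_t).$$
For each equation $y_s+y_t=y_r$, introduce the line $q_{0s}\vee q_\infty$ and declare it incident to $q_{tr}$. For each equation $y_sy_t=y_r$, do the same with the line $q_0\vee q_{1s}$. Finally introduce $h_0\cap h_1$ and $v_0\cap v_1$. Together with $q_{00}$ and $q_{11}$ they form the second frame.

The two arguments of each join or meet are distinct for all values of the parameters. Hence the new element is uniquely determined over any base ring, and it is represented by the cross product. The extra incidences are exactly the equations of $Y$. The normalization of the frame and the choice of representing vectors account for the factor $K$.
\end{proof}

\section{Proof of the main result}

We treat the projective and the quadratic case together.

\begin{Theorem}\label{thm:main}
Let $Y$ be an affine scheme of finite type over $\Q$, and let $\mathcal P$ be either $\Pois(\PP^{N-1})$ or $\QPois_N$. For every sufficiently large $N$ there are a $\GL(V)$-stable open subscheme $U\subset\mathcal P$ and an invariant smooth surjective morphism $U\to Y$ whose geometric fibres are irreducible and unirational.
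\end{Theorem}

We regard $\mathcal P$ as a subscheme of $\X^2$, using Proposition \ref{prop:cone}. Once the torus has been chosen, we put $\mathfrak s=\mathfrak t_0$ in the projective case and $\mathfrak s=\mathfrak t$ in the quadratic case.

\subsection{The torus invariant case}

Take $I,J,\mathcal I,\mathcal C$ from Proposition \ref{prop:staudt}. The space $V$ is the direct sum of $W$ and of the lines spanned by the following variables:
\begin{itemize}
\item $a_i,b_i,z_i$ for $i\in I$, and $c_j,u_j$ for $j\in J$. We call $a_i,b_i,c_j$ the \emph{sources}.
\item $m_{ij}$ for $(i,j)\in (I\times J)\setminus\mathcal I$.
\item $f_\tau,g_\tau$ for $\tau$ in a finite set of \emph{tags}. Each tag is attached to a source $x_\tau$. Every source carries at least two tags, and different sources carry different numbers of tags.
\item Any number of \emph{idle} variables, so that $N=\dim V$ can be any large integer.
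\end{itemize}
We call $W$ and these lines the \emph{blocks}. Let $D$ be the torus that rescales each block independently. Its Lie algebra $\mathfrak d$ has as a basis the Euler fields $E_W$, $E_x$ of the blocks.

Let $T\subset D$ be the subtorus whose character lattice is free on $\omega,\alpha_i,\beta_i,\upsilon_j,\gamma_\tau$ and one further generator for each idle variable. An idle variable has its own generator as weight, and the other weights are as follows.
$$
\begin{array}{c|c|c|c|c|c|c|c|c}
W&a_i&b_i&z_i&u_j&c_j&m_{ij}&g_\tau&f_\tau\\\hline
\omega&\alpha_i&\beta_i&\alpha_i+\beta_i-\omega&\upsilon_j&2\upsilon_j-\omega&2\upsilon_j-\beta_i&\gamma_\tau&2\gamma_\tau-\mathrm{wt}(x_\tau)
\end{array}
$$
These weights are distinct, so the blocks are the weight spaces of $T$. The coefficients of each weight add up to $1$, so $T$ contains the scalars. Clearly $\dim\mathfrak t_0\geq4$.

For $p_i\in W$, $l_j\in W^*$ and scalars $s_{ij},t_{ij},t_\tau$, consider the $T$-invariant bivector fields
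\begin{gather*}
P_i=z_ip_i\,\partial_{a_i}\wedge\partial_{b_i},\qquad
L_j=u_j^2\,\partial_{l_j}\wedge\partial_{c_j},\qquad
\Theta_\tau=t_\tau\, g_\tau^2\,\partial_{x_\tau}\wedge\partial_{f_\tau},\\
M_{ij}=s_{ij}\,z_im_{ij}\,\partial_{a_i}\wedge\partial_{c_j},\qquad
M'_{ij}=t_{ij}\,u_j^2\,\partial_{m_{ij}}\wedge\partial_{b_i}.
\end{gather*}
Here $\partial_l$ is the constant vector field with $\partial_l(w)=l(w)$ for $w\in W$ that kills the other variables. Let $\sigma$ be the sum of all these bivector fields. We refer to them as the \emph{summands} of $\sigma$. They have distinct $D$-weights.

\begin{Lemma}\label{lem:jacobi}
Up to a nonzero constant,
$$[\sigma,\sigma]=\sum_{i,j}\bigl(l_j(p_i)-s_{ij}t_{ij}\bigr)\,z_iu_j^2\,\partial_{a_i}\wedge\partial_{b_i}\wedge\partial_{c_j},$$
where $s_{ij}t_{ij}$ is read as $0$ for $(i,j)\in\mathcal I$.
\end{Lemma}

\begin{proof}
The variables $z_i,u_j,g_\tau$ are central for the bracket defined by $\sigma$. A double bracket of coordinates therefore vanishes unless the inner bracket is, up to sign, $\{a_i,b_i\}=z_ip_i$ or $\{a_i,c_j\}=s_{ij}z_im_{ij}$. The only ones that remain are
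$$\{\{a_i,b_i\},c_j\}=l_j(p_i)z_iu_j^2,\qquad\{\{c_j,a_i\},b_i\}=-s_{ij}t_{ij}z_iu_j^2.\qedhere$$
\end{proof}

There are other $T$-invariant bivector fields, which we now list.

\begin{Lemma}\label{lem:list}
Every $T$-invariant element of $\X^2$ can be written uniquely as $R+\sigma+\eta$, where $R$ is $D$-invariant, $\sigma$ is as above, and $\eta$ is a combination of monomials with the following properties. They have nonzero $D$-weight, they involve no $f_\tau$ or $g_\tau$, and each of them either has a source among its outputs or involves only the variables $m_{ij}$.
\end{Lemma}

\begin{proof}
A $T$-invariant monomial that is not $D$-invariant gives two different unordered pairs of blocks with the same total weight. Since the weights of the blocks are distinct, the two pairs are disjoint. In particular no idle variable occurs. There are three cases.

\emph{Some $f_\tau$ or $g_\tau$ occurs.} Comparing coefficients of $\gamma_\tau$ shows that the pairs are $\{g_\tau,g_\tau\}$ and $\{f_\tau,x_\tau\}$. The first cannot be a pair of inputs, so we get $\Theta_\tau$.

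\emph{No $f_\tau$ or $g_\tau$ occurs, but some $a_i$ or $z_i$ does.} Comparing coefficients of $\alpha_i$ shows that the pairs are $\{a_i,x\}$ and $\{z_i,x'\}$ with $\mathrm{wt}(x)-\mathrm{wt}(x')=\beta_i-\omega$. By disjointness, $(x,x')$ is $(b_i,W)$ or $(c_j,m_{ij})$. We get a term of $P_i$ or $M_{ij}$, or a monomial with output $a_i$.

\emph{Only the blocks $W,b_i,u_j,c_j,m_{ij}$ occur.} Adjoin an index $0$ to $I$, and put $b_0=W$, $\beta_0=\omega$ and $m_{0j}=c_j$. Comparing coefficients of the $\upsilon_j$, and then of the $\beta_i$, leaves the possibilities
$$\{u_j,u_j\},\{m_{ij},b_i\};\qquad\{m_{ij},b_i\},\{m_{i'j},b_{i'}\};\qquad\{m_{ij},m_{i'j'}\},\{m_{ij'},m_{i'j}\}.$$
The first gives a term of $L_j$ or $M'_{ij}$. In the second, both pairs contain a source. In the third, both pairs contain a source if $i$ or $i'$ is $0$. Otherwise only the original variables $m_{ij}$ occur.
\end{proof}

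Let $\mathcal P^T$ be the intersection of $\mathcal P$ with the $T$-invariant part of $\X^2$. Let $\Omega_1\subset\mathcal P^T$ be the open subscheme where all $t_{ij}$ and $t_\tau$ are invertible and $(p,l)$ satisfies the open conditions defining $\mathcal C$.

\begin{Proposition}\label{prop:invariant}
The points of $\Omega_1$ with values in any $\Q$-algebra are exactly the bivector fields $R+\sigma$ such that $R$ lies in $\Lambda^2\mathfrak s$, the configuration $(p,l)$ lies in $\mathcal C$, the $t_{ij}$ and $t_\tau$ are invertible, and $s_{ij}=l_j(p_i)/t_{ij}$. Hence, for some $e$,
$$\Omega_1\cong\mathcal C\times\Gm^e\times\Lambda^2\mathfrak s.$$
\end{Proposition}

\begin{proof}
Such bivector fields are Poisson by Lemma \ref{lem:jacobi} and \eqref{eq:twist}. We always have $\dv\sigma=0$, because no summand has a block that is both an input and an output. The projective case therefore follows from the quadratic one. Conversely, let $\pi=R+\sigma+\eta$ be a point of $\Omega_1$. We decompose the equation $[\pi,\pi]=0$ into $D$-weights.

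\emph{Step 1: $\eta=0$.} Fix a tag $\tau$. The only term of $\pi$ with nonzero weight under $E_{g_\tau}$ is $\Theta_\tau$, and it commutes with $\sigma$. So $[\Theta_\tau,R+\eta]=0$. The bracket $[\Theta_\tau,R]$ has the $D$-weight of $\Theta_\tau$, and no term of $[\Theta_\tau,\eta]$ does. Hence
$$0=[\Theta_\tau,\eta]=\pm t_\tau g_\tau^2\,\partial_{f_\tau}\wedge\frac{\partial\eta}{\partial x_\tau}.$$
As $t_\tau$ is invertible and $\eta$ does not involve $f_\tau$, no monomial of $\eta$ has output $x_\tau$. Every source has a tag, so $\eta$ involves only the variables $m_{ij}$.

Now take the part of $[\pi,\pi]$ that has weight $2$ under $E_{u_j}$, weight $-1$ under $E_{b_i}$, and weight $0$ under the Euler fields of all other variables of the types $z,u,g$. It equals $2[M'_{ij},R+\eta]$. Separating $D$-weights as before gives
$$0=[M'_{ij},\eta]=\pm t_{ij}u_j^2\,\partial_{b_i}\wedge\frac{\partial\eta}{\partial m_{ij}}.$$
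So no $m_{ij}$ is an output of $\eta$ either, and $\eta=0$.

\emph{Step 2: the equations for $\sigma$.} Grade polyvector fields by their total weight in the variables $z_i,u_j,g_\tau$. Then $[R,R]$ has degree $0$, $[R,\sigma]$ has components of degrees $1$ and $2$, and $[\sigma,\sigma]$ has degree $3$. All three therefore vanish. By Lemma \ref{lem:jacobi}, $(p,l)$ lies in $\mathcal C$ and $s_{ij}t_{ij}=l_j(p_i)$. Since the summands of $\sigma$ have distinct $D$-weights,
\begin{equation}\label{eq:commute}
[R,\rho]=0\qquad\text{for every summand $\rho$ of $\sigma$.}
\end{equation}

\emph{Step 3: $R$ lies in $\Lambda^2\mathfrak d$.} Write
$$R=R_0+\sum_xA_x\wedge E_x+B.$$
Here $x$ runs over the variables outside $W$ and $R_0$ is a combination of the $E_x\wedge E_{x'}$. The $A_x$ are linear vector fields, and $B$ is a quadratic bivector field, in the variables of $W$.

By \eqref{eq:leibniz}, the terms of $[R,P_i]$ that contain no $\partial_l$ add up to
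$$\sum_xz_i\bigl(\kappa_{x,i}\,p_i-A_x(p_i)\bigr)\,E_x\wedge\partial_{a_i}\wedge\partial_{b_i}$$
for certain scalars $\kappa_{x,i}$. So $A_x(p_i)=\kappa_{x,i}p_i$ unless $x$ is $a_i$ or $b_i$. For a given $x$ this excludes at most one index $i$. Thus all four vectors of one of the two frames are eigenvectors of $A_x$. Three of them form a basis, in which the fourth has invertible coordinates. Hence $A_x$ is a multiple of $E_W$.

The remaining terms of $[R,P_i]=0$ now say that $B(dp_i,-)=\kappa_i\,p_iE_W$ for a scalar $\kappa_i$. Let $p_1,p_2,p_3$ be three vectors of a frame. Then $B(dp_i,dp_{i'})=\kappa_ip_ip_{i'}$, so antisymmetry gives $\kappa_i+\kappa_{i'}=0$ for all $i,i'\in\{1,2,3\}$. These scalars therefore vanish, and $B=0$.

\emph{Step 4: $R$ lies in $\Lambda^2\mathfrak t$.} Let $\rho$ be one of $P_i,L_j,M'_{ij},\Theta_\tau$, and let $\mu_\rho\in\mathfrak d^*$ be its weight. The coefficients of $\rho$ generate the unit ideal of the base ring. Formula \eqref{eq:twist}, applied to $D$, turns \eqref{eq:commute} into $R(\mu_\rho)\wedge\rho=0$. So $R(\mu_\rho)$ is a combination of the Euler fields of the two input blocks of $\rho$. The form $\mu_\rho$ takes the value $-1$ on both of these fields, and it vanishes on $R(\mu_\rho)$ by antisymmetry. Hence $R(\mu_\rho)$ is a multiple of their difference.

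Fix a source $x$ and one summand $P_i$, $L_j$ or $M'_{ij}$ with input $x$. Let $\mathcal S$ consist of this summand and of the $\Theta_\tau$ attached to $x$. For $\rho\in\mathcal S$ write
$$R(\mu_\rho)=\kappa_\rho(E_x-E_{y_\rho}),$$
where $y_\rho$ is the other input block. If $\rho'\in\mathcal S$ is different from $\rho$, it does not involve $y_\rho$, so $\mu_{\rho'}(R(\mu_\rho))=-\kappa_\rho$. Antisymmetry of $R$ gives $\kappa_\rho+\kappa_{\rho'}=0$. The set $\mathcal S$ has at least three elements, so all the $\kappa_\rho$ vanish.

Each of $P_i,L_j,M'_{ij},\Theta_\tau$ belongs to such a set $\mathcal S$. Thus $R(\mu_\rho)=0$ for all of them. The equations $\mu_\rho=0$ express the weights of $z_i,c_j,m_{ij},f_\tau$ as in the table, so they cut out $\mathfrak t$ in $\mathfrak d$. Therefore $R$ lies in $\Lambda^2\mathfrak t$.
\end{proof}

\subsection{The general case}

Let $\Omega\subset\Omega_1$ be the open subscheme of nonresonant points. Propositions \ref{prop:staudt} and \ref{prop:invariant} give a smooth morphism $\varphi\colon\Omega\to Y$. Its geometric fibres are open in $K\times\Gm^e\times\Lambda^2\mathfrak s$, and they are nonempty by Proposition \ref{prop:twist}.

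Put $G=\GL(V)$. Let $G_0$ be the centralizer of $T$, that is, the group preserving every block. Let $H$ be the group generated by $G_0$, the permutations of the idle variables, and the permutations of the tags attached to each source. Then $H$ normalizes $T$ and contains $G_0$ with finite index. It preserves $\Omega$, and $\varphi$ is $H$-invariant. The quotient $G\times^H\Omega$ is a scheme, being open in the affine scheme $G\times^H\mathcal P^T$.

\begin{Proposition}\label{prop:open}
The morphism $G\times^H\Omega\to\mathcal P$, $(g,\pi)\mapsto g\pi$, is an open immersion.
\end{Proposition}

This implies Theorem \ref{thm:main}. Take $U$ to be the image. The invariant map $(g,\pi)\mapsto\varphi(\pi)$ descends to a smooth surjection $U\to Y$. Its fibre over a geometric point $y$ is the image of the irreducible rational variety $G\times\varphi^{-1}(y)$.

\begin{proof}[Proof of Proposition \ref{prop:open}]
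It is enough to show that the morphism is \'etale and injective on geometric points.

\emph{It is \'etale.} We may replace $H$ by $G_0$, and we use the infinitesimal lifting criterion. Let $A'\to A$ be a surjection of local Artin $\overline\Q$-algebras whose kernel $\mathfrak a$ is killed by the maximal ideal. Let $\pi'\in\mathcal P(A')$ reduce to $g\pi$, with $g\in G(A)$ and $\pi\in\Omega(A)$. After acting by a lift of $g^{-1}$, we may assume that $g=1$. Let $\bar\pi$ be the closed point of $\pi$.

Write $\pi'=\pi'_0+\pi'_{\neq}$, where $\pi'_0$ is $T$-invariant and $\pi'_{\neq}\in\mathfrak a\otimes\X^2_{\neq}$. The equation $[\pi',\pi']=0$ splits into
$$[\pi'_0,\pi'_0]=0,\qquad[\bar\pi,\pi'_{\neq}]=0.$$
The divergence preserves weights, so in both of our cases $\pi'_0\in\Omega(A')$. Up to the action of $G_0$, a lift of $(1,\pi)$ has a unique representative $(1+\xi,\pi'')$ with $\xi\in\mathfrak a\otimes\X^1_{\neq}$ and $\pi''$ a lift of $\pi$. Its image in $\mathcal P$ is $\pi''+[\xi,\bar\pi]$. This equals $\pi'$ exactly when $\pi''=\pi'_0$ and $[\xi,\bar\pi]=\pi'_{\neq}$. By exactness of \eqref{eq:complex}, there is exactly one such $\xi$.

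\emph{It is injective.} We first show that the stabilizer of a geometric point $\pi=R+\sigma$ of $\Omega$ has Lie algebra $\mathfrak t$. By \eqref{eq:complex}, a linear vector field $X$ with $[X,\pi]=0$ is $T$-invariant, so it preserves the blocks. It commutes with $R$, and hence with every summand of $\sigma$. Since it commutes with the $P_i$, it has a frame of eigenvectors in $W$, so $X\in\mathfrak d$. Then $\mu_\rho(X)=0$ for the summands $\rho$ of Step 4, which means that $X\in\mathfrak t$.

Now suppose that $g\pi=\pi'$, where $\pi=R+\sigma$ and $\pi'=R'+\sigma'$ are geometric points of $\Omega$. We must show that $g\in H$. The torus $T$ is the identity component of both stabilizers, so $g$ normalizes $T$. It therefore preserves $W$ and permutes the other blocks, and it sends the nonzero summands of $\sigma$ to those of $\sigma'$.

The $L_j$ are the summands with input $W$, so the lines $u_j$ are permuted among themselves. The $\Theta_\tau$ are the summands whose outputs are twice the same variable, different from all $u_j$. So they too are permuted. Of the two inputs of $\Theta_\tau$, only $x_\tau$ occurs in another summand. Hence $g$ permutes the sources and preserves their numbers of tags. These numbers are distinct, so $g$ fixes the line of every source. The summands $P_i$, $L_j$ and $M'_{ij}$ then show that it fixes the lines of $z_i$, $u_j$ and $m_{ij}$. Thus $g\in H$.
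\end{proof}

\subsection{Remarks about the hypotheses}

Some arithmetic hypothesis on $Y$ is necessary. The schemes $\Pois(\PP^n)$ are defined over $\Q$, so all their complex irreducible components are defined over $\overline\Q$.

We have not tried to keep $N$ small, and we do not know the first dimension in which a given pathology appears. The theorem also makes no assertion about the locus of generically symplectic structures.

\section{Applications}

\subsection{Singularities and irreducible components}

\begin{Corollary}\label{cor:components}
Each of the following statements holds for all sufficiently large $n$.
\begin{enumerate}
\item Given a complex point $y$ of a scheme $Y$ of finite type over $\Q$, some completed local ring of $\Pois(\PP^n)_\C$ is a formal power series ring over $\widehat{\mathcal O}_{Y_\C,y}$.
\item Given $e\geq1$, some irreducible component of $\Pois(\PP^n)_\C$ has multiplicity $e$.
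\item Given an irreducible variety $Z$ over $\overline\Q$, some irreducible component of $\Pois(\PP^n)_{\overline\Q}$ has a dominant rational map to $Z$. In particular there are components that are not unirational.
\item Given a number field $F\subset\overline\Q$, some irreducible component of $\Pois(\PP^n)_{\overline\Q}$ has field of definition $F$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (1), apply Theorem \ref{thm:main} to an affine neighbourhood of $y$.

The morphism $U\to Y$ is open and has irreducible geometric fibres. So it induces a Galois equivariant bijection between the geometric irreducible components of $U$ and those of $Y$. Being smooth, it preserves their multiplicities. For (2), take $Y=\Spec\Q[t]/(t^e)$. For (3), descend an affine open subset of $Z$ to a number field and regard it as a scheme over $\Q$. An elliptic curve $Z$ gives a component that is not unirational. For (4), take $Y=\Spec F$.
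\end{proof}

\subsection{Quantum polynomial rings}\label{sec:quantum}

From now on we work over $\C$. By a \emph{quantum polynomial ring} in $N$ variables we mean a Koszul, Artin--Schelter regular algebra with Hilbert series $(1-t)^{-N}$.

Let $\Quad_N$ be the locally closed subscheme of the Grassmannian of subspaces $Q\subset V\otimes V$ of dimension $\binom N2$ on which $V^{\otimes3}/(Q\otimes V+V\otimes Q)$ is locally free of rank $\binom{N+2}3$. A point $Q$ defines the quadratic algebra with generators $V$ and relations $Q$. The polynomial ring corresponds to the point $o=\Lambda^2V$. At every Koszul point, the completion of $\Quad_N$ is the base of a versal graded deformation (Lemma \ref{lem:versal}).

\begin{Theorem}\label{thm:quantum}
Let $y$ be a complex point of a scheme $Y$ of finite type over $\Q$. For every sufficiently large $N$ there is a quantum polynomial ring in $N$ variables at which the completed local ring of $\Quad_N$ is a formal power series ring over $\widehat{\mathcal O}_{Y_\C,y}$.
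\end{Theorem}

\begin{proof}
By Theorem \ref{thm:main} there is a complex point $\pi\neq0$ of $\QPois_N$ whose completed local ring has the required form. By homogeneity the same holds at $\lambda\pi$ for every $\lambda\neq0$.

The completions of $\QPois_N$ at $0$ and of $\Quad_N$ at $o$ are isomorphic (Proposition \ref{prop:hull}). By Artin approximation \cite[Corollary 2.6]{Artin}, two pointed schemes of finite type with isomorphic completions have a common \'etale neighbourhood. So there are \'etale morphisms
$$(\QPois_N,0)\longleftarrow(Z,\zeta)\longrightarrow(\Quad_N,o).$$
Let $C$ be the connected component through $\zeta$ of the preimage of the line $\C\pi$. It is a smooth irreducible curve.

By Lemma \ref{lem:regular}, there are countably many open neighbourhoods of $o$ whose intersection consists of quantum polynomial rings. The preimage of each in $C$ contains $\zeta$, so it has finite complement. Since $C$ is uncountable, it has a point that maps both to a quantum polynomial ring and to some $\lambda\pi$ with $\lambda\neq0$. \'Etale morphisms preserve completed local rings, which proves the theorem.
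\end{proof}

\appendix
\section{Recollections about deformations of quadratic algebras}

We state the known results used in Section \ref{sec:quantum} and derive from them the forms that we need. For a connected graded $\C$-algebra $S$, let $\Def_S$ be the functor of isomorphism classes of flat graded deformations of $S$ over local Artin $\C$-algebras.

\begin{Theorem}[{Koszul deformation principle \cite{Drinfeld}, \cite[Chapter 6]{PP}}]\label{thm:koszul}
Consider a family of quadratic algebras over a scheme of finite type, whose components of degree at most $3$ are locally free of finite rank. Suppose that the fibre at a point $z$ is Koszul. Then for every $d$ there is a neighbourhood of $z$ over which the components of degree at most $d$ are locally free and the fibres satisfy the Koszul condition in internal degrees at most $d$.
\end{Theorem}

\begin{Lemma}\label{lem:versal}
If a point of $\Quad_N$ defines a Koszul algebra $S$, then the completion of $\Quad_N$ at that point maps smoothly to $\Def_S$.
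\end{Lemma}

\begin{proof}
The map exists by Theorem \ref{thm:koszul}. By Nakayama's lemma, a flat graded deformation of $S$ is generated in degree one and has quadratic relations. So a point of the completion is the same as a deformation together with a lift of the basis of $S_1$. Such bases lift along surjections of Artin rings, which gives smoothness.
\end{proof}

\begin{Lemma}\label{lem:regular}
There are countably many open neighbourhoods of $o$ in $\Quad_N$ whose common complex points are all quantum polynomial rings.
\end{Lemma}

\begin{proof}
Apply Theorem \ref{thm:koszul} at $o$, for every $d$, to the universal family and to its quadratic dual. On the intersection of the resulting neighbourhoods, the algebras are Koszul with Hilbert series $(1-t)^{-N}$, and their duals have Hilbert series $(1+t)^N$. In particular they have global dimension $N$.

At $o$ the dual is an exterior algebra. Its multiplication pairings into degree $N$ are perfect, and they remain so on an open neighbourhood. Finally, a Koszul algebra of finite global dimension is Gorenstein if and only if its dual is Frobenius \cite[Proposition 5.10]{Smith}.
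\end{proof}

\begin{Theorem}[Kontsevich \cite{Kontsevich}]\label{thm:formality}
There is a $\GL(V)$-equivariant $L_\infty$ morphism from the polynomial polyvector fields on $\mathbb A^N$ to the Hochschild cochains of $S=\C[x_1,\dots,x_N]$, whose first component is the Hochschild--Kostant--Rosenberg map. Moreover, an $L_\infty$ quasi-isomorphism of dg Lie algebras induces an isomorphism between their functors of Maurer--Cartan elements modulo gauge equivalence.
\end{Theorem}

The following consequence is well known; compare \cite{KontsevichAlg}.

\begin{Proposition}\label{prop:hull}
The completion of $\QPois_N$ at $0$ is isomorphic to the completion of $\Quad_N$ at $o$.
\end{Proposition}

\begin{proof}
By equivariance under scalars, the morphism of Theorem \ref{thm:formality} restricts to an $L_\infty$ morphism from $\X^\bullet$ to the degree preserving Hochschild cochains of $S$. It is a quasi-isomorphism by the graded Hochschild--Kostant--Rosenberg theorem. Hence $\Def_S$ is isomorphic to the functor of Maurer--Cartan elements of $\X^\bullet$ modulo gauge equivalence.

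The completion of $\QPois_N$ at $0$ is the functor of these Maurer--Cartan elements. It maps smoothly to the quotient by gauge equivalence. The map is bijective on tangent spaces, because $\X^\bullet$ has zero differential.

The completion of $\Quad_N$ at $o$ maps smoothly to $\Def_S$ by Lemma \ref{lem:versal}. This map is also bijective on tangent spaces, because a first order change of basis of $V$ does not move the point $\Lambda^2V$.

Both completions are therefore hulls of $\Def_S$, and any two hulls are isomorphic \cite[Proposition 2.9]{Schlessinger}.
\end{proof}

\end{document}
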